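\documentclass[10pt,a4paper]{amsart}
\usepackage[hmargin=20mm,vmargin=20mm]{geometry}
\usepackage{amssymb,enumerate}
\newtheorem{thm}{Theorem}
\newtheorem{step}{Step}
\newtheorem{fact}{Fact}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\eps}{\varepsilon}
\begin{document}

\title[Almost finitely presented subgroups of systolic groups]{Almost finitely presented subgroups of systolic groups are systolic in dimension two, but not in general}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Systolic complex, systolic group, hyperbolic group, finiteness properties}
\subjclass[2020]{20F65, 20F67, 05E18}
\begin{abstract}
Finitely presented subgroups of systolic groups are known to be systolic. We show that type $\FP_2$ over any ring suffices when links of edges are chordal, in particular in dimension two. We also show that this restriction cannot be removed. For every $k\geq6$ there is a hyperbolic $k$-systolic group, acting geometrically on a three-dimensional systolic complex, with a subgroup of type $\FP$ that is not finitely presented. This answers a question of R.~Kropholler on subgroups of hyperbolic groups.
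\end{abstract}
\maketitle

\section{Introduction}

Systolic complexes entered group theory in \cite{H,JS} as a simplicial counterpart of CAT(0) spaces. Unlike CAT(0) groups and hyperbolic groups, systolic groups pass their geometry on to all finitely presented subgroups. This is due to Wise \cite{W} in the torsion-free case, and to Zadnik \cite{Z} and independently Hanlon and Mart\'inez-Pedroza \cite{HM} in general. Finite generation is not enough, see \cite{Z}. Between these two hypotheses lie the homological finiteness conditions.

\begin{defn}
A path or a cycle in a simplicial complex is \emph{induced} if no edge of the complex joins two of its non-consecutive vertices. A flag complex is \emph{$k$-large} if it has no induced cycle of length $n$ with $4\leq n<k$, and \emph{chordal} if it is $k$-large for all $k$. For $k\geq 6$, a connected and simply connected $k$-large complex is \emph{$k$-systolic}, and so is a group acting on such a complex properly and cocompactly. \emph{Systolic} means $6$-systolic.

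Let $R\neq0$ be a commutative ring with unit. A group $H$ is of \emph{type $\FP_2(R)$} if the trivial $RH$-module $R$ has a projective resolution that is finitely generated in degrees at most two. It is of \emph{type $\FP$} if $\Z$ has a finite resolution by finitely generated projective $\Z H$-modules.
\end{defn}

Finitely presented groups and groups of type $\FP$ are of type $\FP_2(R)$ for every $R$. We prove two theorems. The first extends the results above to this larger class.

\begin{thm}\label{pos}
Let $k\geq6$, and let a group $H$ of type $\FP_2(R)$ act properly on a locally finite $k$-systolic complex $X$. Then $H$ acts properly and cocompactly on a connected $k$-large complex $Y$ with $H_1(Y;R)=0$. Moreover, $Y$ can be chosen simply connected, so that $H$ is $k$-systolic, in each of the following cases:
\begin{enumerate}[(a)]
\item $H$ is finitely presented;
\item the link of every edge of $X$ is chordal, for example $\dim X\leq2$.
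\end{enumerate}
\end{thm}

It is natural to hope that $H$ is always systolic, or at least when it is of type $\FP$. The second theorem shows that it is not.

\begin{thm}\label{neg}
For every $k\geq6$ there is a torsion-free hyperbolic $k$-systolic group $G$ and an epimorphism $G\to\Z$ whose kernel is of type $\FP$ but not finitely presented, hence not systolic. The group $G$ also acts properly and cocompactly on a three-dimensional systolic complex.
\end{thm}

Thus the bound on the dimension in (b) is optimal for systolic complexes. Since links in a $k$-systolic complex are $k$-large, ``chordal'' cannot be replaced by ``$k$-large'' for any fixed $k$ either.

Case (a) of Theorem~\ref{pos} is the most general form of the subgroup theorem that we found in the literature. It is implicit in \cite{HM} and stated by Osajda in \cite{O2}. The closest predecessor of case (b) is Gersten's theorem \cite{G} that subgroups of type $\FP_2$ in hyperbolic groups of cohomological dimension two are hyperbolic. Case (b) needs no hyperbolicity.

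Groups of type $\FP$ that are not finitely presented were first constructed by Bestvina and Brady \cite{BB}, inside right-angled Artin groups. Kropholler \cite{K} found subgroups of hyperbolic groups that are of type $\FP_2$ and not finitely presented. His examples are not of type $\FP_3$, and he asked whether there are examples of type $\FP_n$ for $n>2$ or $n=\infty$ \cite[Question~1]{K}. Theorem~\ref{neg} answers this affirmatively for all $n$. Like the recent examples with finitely presented kernel in \cite{IMN}, ours come from right-angled Coxeter groups by the colouring method of Jankiewicz, Norin and Wise \cite{JNW}.

\subsection{Notation and outline}

Paths and cycles are embedded and lie in the one-skeleton, and distances are measured there. A cycle of length three counts as induced. Homology has integer coefficients unless stated otherwise. We use the following criterion of \cite[\S1]{JS}.

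\begin{fact}\label{local}
For $k\geq6$, a simplicial complex is $k$-large if and only if the links of its vertices are $k$-large and it has no homotopically nontrivial cycle of length less than $k$.
\end{fact}

For Theorem~\ref{pos} we adapt the maximal extension argument of \cite{Z}. The new point is that under (b) full subcomplexes of $X$ have free fundamental groups, and these have no nontrivial perfect subgroups.

For Theorem~\ref{neg} we need a $k$-large two-complex $L$ in which eight prescribed subcomplexes are acyclic. We start from a graph and kill each of its fundamental cycles by attaching an oriented surface. A surface affects all eight subcomplexes, so we complete it to a \emph{piece} that acts on homology as a single two-cell in one of them. The price is that the piece must be attached along many additional edges, which create more cycles than it kills. A finite group constructed by Otto \cite{Ot1} lets many pieces share these edges without forming short cycles. There are then enough pieces to kill every cycle exactly once.

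\section{Proof of Theorem~\ref{pos}}

\begin{step}\label{start}
There are a connected flag complex $Y_0$ with $H_1(Y_0;R)=0$, a free cocompact action of $H$ on $Y_0$, and an equivariant simplicial map $f:Y_0\to X$. If $H$ is finitely presented, $Y_0$ can be chosen simply connected.
\end{step}

\begin{proof}
Since $H$ is of type $\FP_2(R)$, it is finitely generated, and the first homology of its Cayley graph with coefficients in $R$ is a finitely generated $RH$-module. Attach finitely many free orbits of discs along edge loops to kill this module, or to kill the fundamental group if $H$ is finitely presented. Triangulate the result equivariantly.

The action is free and $X$ is simply connected, so there is an equivariant continuous map to $X$. After finitely many barycentric subdivisions the complex is flag, and every open star is mapped into the open star of a vertex of $X$. Choosing such a vertex for one star in each orbit defines an equivariant simplicial map.
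\end{proof}

\begin{step}\label{max}
The action extends to a proper and cocompact action on a $k$-large complex $Y\supseteq Y_0$ with the same vertices, such that $\pi_1(Y_0)\to\pi_1(Y)$ is onto.
\end{step}

\begin{proof}
Call two vertices of $Y_0$ \emph{close} if their images under $f$ are equal or adjacent. The map $f$ is finite-to-one on vertices and $X$ is locally finite, so there are finitely many orbits of close pairs. Consider the $H$-invariant flag complexes on the vertex set of $Y_0$ that contain $Y_0$, whose edges join close vertices, and onto whose fundamental group $\pi_1(Y_0)$ surjects. Let $Y$ be a maximal one. The action on $Y$ is proper and cocompact.

Two close vertices with a common neighbour in $Y$ are adjacent. Otherwise we could add the orbit of the missing edge and take the flag completion, and each new edge would be homotopic to a path of length two in $Y$.

Suppose that $y_1,\dots,y_n$ is an induced cycle in $Y$ with $4\leq n<k$. By the last paragraph, no $y_l$ is close to $y_{l+2}$. Hence $f(y_l)\neq f(y_{l+1})$ for all $l$. Since $y_1$ and $y_n$ are close, we can choose a close pair $y_i,y_j$ with $j-i\geq2$ as small as possible. Then $j-i\geq3$. Also $f(y_i)\neq f(y_j)$, because $y_i$ is not close to $y_{j-1}$. By minimality, $f(y_i),\dots,f(y_j)$ is an induced cycle in $X$ of length between $4$ and $n$, a contradiction.
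\end{proof}

This proves the first assertion of Theorem~\ref{pos} and case (a). Assume (b) from now on. It remains to show that $H$ is finitely presented.

\begin{step}\label{free}
Every connected full subcomplex $Z$ of $X$ has free fundamental group.
\end{step}

\begin{proof}
Number the vertices $v_0,v_1,\dots$ of $X$ by breadth-first search. By a theorem of Chepoi \cite{C1}, each $v_i$ with $i\geq1$ has an earlier neighbour $w_i$ that is adjacent to all other earlier neighbours of $v_i$. (The theorem concerns finite bridged graphs. It applies to the balls around $v_0$, which are convex, because one-skeleta of systolic complexes are bridged \cite{C2}.)

Let $Z_i$ be spanned by the vertices of $Z$ with index at most $i$. If $v_i\in Z$ and $i\geq1$, then $Z_i$ is obtained from $Z_{i-1}$ by coning off the subcomplex $\Lambda$ spanned by the earlier neighbours of $v_i$ in $Z$. If $w_i\in Z$, then $\Lambda$ is a cone. Otherwise $\Lambda$ is a full subcomplex of the link of the edge $v_iw_i$, so it is chordal. In both cases the components of $\Lambda$ are simply connected, since a shortest homotopically nontrivial cycle in a flag complex is induced and has length at least four.

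By van Kampen's theorem, coning off $\Lambda$ has the same effect on $\pi_0$ and $\pi_1$ as joining $v_i$ by one edge to each component of $\Lambda$. These edges, for all $i$, form a graph whose inclusion into $Z$ is an isomorphism on $\pi_1$.
\end{proof}

\begin{step}
The group $H$ is finitely presented.
\end{step}

\begin{proof}
Let $Z$ be the full subcomplex spanned by $f(Y_0)$. It is connected, $H$-invariant and cocompact. The image of $\pi_1(Y_0)$ in $\pi_1(Z)$ is free by Step~\ref{free}, and its first homology with coefficients in $R$ vanishes. So it is trivial, and $f$ lifts to a map $\tilde f:Y_0\to\tilde Z$ into the universal cover.

Let $\tilde H$ be the group of pairs $(h,\tilde h)$, where $h\in H$ and $\tilde h$ is a lift of $h|_Z$ to $\tilde Z$. It acts properly and cocompactly on $\tilde Z$, so it is finitely presented. Every $h\in H$ has a unique lift with $\tilde h\circ\tilde f=\tilde f\circ h$, and this defines a homomorphic section of $\tilde H\to H$. Thus $H$ is a retract of a finitely presented group, and so is finitely presented.
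\end{proof}

\section{Proof of Theorem~\ref{neg}}

Fix $k\geq6$, and call a path or cycle \emph{short} if its length is less than $k$.

A \emph{signed complex} is a finite simplicial complex in which every vertex has a \emph{type} $(i,\pm)$, consisting of a \emph{colour} $i\in\{1,2,3\}$ and a sign, such that adjacent vertices have different colours. It has dimension at most two, and it is $k$-large exactly when every short induced cycle bounds a triangle. All identifications below preserve types.

For $\delta\in\{+,-\}^3$, the \emph{octant} $K_\delta$ of a signed complex $K$ is the full subcomplex spanned by the vertices of types $(1,\delta_1)$, $(2,\delta_2)$ and $(3,\delta_3)$. A triangle lies in $K_\delta$ for exactly one $\delta$, and an edge for exactly two. Our goal is a $k$-large signed complex $L$ with acyclic octants and $H_2(L)\neq0$.

An \emph{arbor} is a signed graph that uses only two colours, has no short cycle, and all of whose octants are nonempty trees.

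\begin{step}\label{arbor}
Let $Z$ be a finite set of vertices whose types use two given colours. There is an arbor in these colours that contains $Z$, and in which distinct vertices of $Z$ are at distance at least $k$.
\end{step}

\begin{proof}
A ball of radius $k$ in a graph of valence at most six has at most $C=7^k$ vertices. Start with $n=(|Z|+4)C$ isolated vertices of each of the four types. For each of the four pairs of types with different colours, we build a tree of valence at most three on the vertices of these two types. We only ever join vertices whose current distance in the whole graph exceeds $k$. So no short cycle appears, and all valences stay at most six.

First grow a path alternating between the two types. It can be extended whenever more than $C$ vertices of the required type are still unused, so we can continue until it misses at most $C+1$ vertices of each type. Then join each missed vertex to a vertex of the other type on the path, using no vertex of the path twice. This is possible because there are at least $n-C-1>2C$ candidates, of which at most $C$ are too near and at most $C$ are already used.

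Finally choose the vertices representing $Z$ one at a time. Each choice excludes at most $C$ vertices.
\end{proof}

Call a full subcomplex \emph{$k$-convex} if it contains every short induced path whose ends it contains. This relation is transitive.

\begin{fact}\label{glue}
Let $K=K_1\cup K_2$ be a signed complex, where $K_1$ and $K_2$ are $k$-large and $K_1\cap K_2$ is $k$-convex in $K_2$. Then $K$ is $k$-large and $K_1$ is $k$-convex in $K$.
\end{fact}

\begin{proof}
Since $K_1\cap K_2$ is full in $K_2$, the subcomplex $K_1$ is full in $K$. Let $\gamma$ be a short induced path or cycle with vertices both in and outside $K_1$. If it is a path, assume that its ends lie in $K_1$. Then $\gamma$ has a segment in $K_2$ with ends in $K_1\cap K_2$ and nonempty interior outside $K_1$. By $k$-convexity this segment is not an induced path of $K_2$, so its ends are equal or adjacent in $K_2$. Hence $\gamma$ is a cycle contained in $K_2$. Both assertions follow.
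\end{proof}

We use two operations on a $k$-large signed complex $K$.
\begin{itemize}
\item Attaching a \emph{fin} along an edge means adding a new vertex and the triangle it spans with that edge.
\item Let $Z$ be a set of neighbours of a vertex $v$. Take an arbor $\Lambda\supseteq Z$ as in Step~\ref{arbor}, in the two colours different from that of $v$, with all its other vertices new. Attaching a \emph{fan at $v$ over $Z$} means gluing the cone $v*\Lambda$ to $K$ along $v*Z$.
\end{itemize}
An edge is $k$-convex in a triangle, and $v*Z$ is $k$-convex in the $k$-large complex $v*\Lambda$. By Fact~\ref{glue}, both operations produce a $k$-large complex in which $K$ is $k$-convex.

Next we fix the spanning trees. By Step~\ref{arbor} there is an arbor $\Sigma$ in colours $1$ and $2$ with six vertices at pairwise distance at least $k$: two \emph{roots} $r^\pm$ of types $(1,\pm)$, and one \emph{tip} of each of the four types. Let $V$ be a nonempty finite set of vertices of colours $1$ and $2$. For each $v\in V$ take a copy of $\Sigma$, and identify $v$ with the tip of the same type. Then identify all copies of $r^+$, and all copies of $r^-$. Call the resulting graph $T(V)$. It has no short cycle, and no short path joins distinct vertices of $V$. Each octant $T(V)_\delta$ is a wedge of trees at $r^{\delta_1}$, hence a tree.

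Now fix $\eps\in\{+,-\}^3$, and let $x,y,t^+,t^-$ be vertices of types $(1,\eps_1)$, $(2,\eps_2)$, $(1,+)$, $(1,-)$. Let $J$ be the graph $T=T(\{x,y,t^+,t^-\})$ together with an edge $xy$, and let $J^\circ$ be the set of its vertices other than $t^\pm$. The graph $J$ has no short cycle. The octant $J_\eps$ contains a unique cycle $c$, which is induced in $J$ and has even length $2m>2k$.

\begin{step}\label{piece}
There are a $k$-large signed complex $P\supseteq J$, a graph $D\subseteq P$ without vertices of colour $3$, and an oriented surface $S\subseteq P_\eps$ with boundary $c$, with the following properties.
\begin{enumerate}[(i)]
\item $J\cap D=\{t^+,t^-\}$, and $J\cup D$ is a full subcomplex of $P$.
\item If a short induced path of $P$ has its ends in $J\cup D$ and has nonempty interior disjoint from $J\cup D$, then both ends lie in $D$.
\item The homology $H_*(P_\delta,(J\cup D)_\delta)$ vanishes for $\delta\neq\eps$. For $\delta=\eps$ it is infinite cyclic, generated by the class $[S]$ in degree two.
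\end{enumerate}
\end{step}

\begin{proof}
We first construct $S$. The hyperbolic plane is tiled by triangles with all angles $\pi/m$, and the reflection group of this tiling preserves a proper colouring of the vertices by $1,2,3$. This group is residually finite. So it has an orientation-preserving subgroup of finite index whose nontrivial elements move every vertex by at least $k+2$. The quotient $\bar S$ is a closed oriented surface, and it is $(k+2)$-large by Fact~\ref{local}.

Give the vertices of colour $i$ the sign $\eps_i$. Remove the open star of a vertex $v_0$ of colour $3$ to obtain $S$, and identify the boundary of $S$ with $c$. Then $c$ is $k$-convex in $S$. Indeed, a short induced path with ends in $c$ and nonempty interior outside $c$ would form, with $v_0$, an induced cycle in $\bar S$ of length between $4$ and $k+1$. By Fact~\ref{glue}, $J\cup S$ is $k$-large and contains $J$ as a $k$-convex subcomplex.

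Call a pair $(K,E)$ \emph{admissible} if $K$ is obtained from $J\cup S$ by attaching fins and fans, $E\subseteq K$ is a graph containing $J$, and the groups $H_*(K_\delta,E_\delta)$ are as in (iii). Then $K$ is $k$-large and $J$ is $k$-convex in it. We pass from one admissible pair to another by the following rule.
\begin{itemize}
\item[$(*)$] Let $(K,E)$ be admissible, and let $Y$ be the union of $E$ and some fins and fans attached to $K$, with $K\cap Y=E$. If $E'\supseteq J$ is a graph in $Y$ such that $Y_\delta$ collapses onto $E'_\delta$ for every $\delta$, then $(K\cup Y,E')$ is admissible.
\end{itemize}
The rule holds because the inclusions induce isomorphisms
$$H_*(K_\delta,E_\delta)\to H_*((K\cup Y)_\delta,Y_\delta)\leftarrow H_*((K\cup Y)_\delta,E'_\delta).$$
We proceed in three stages.

\medskip
\textbf{Stage (1): an admissible pair.} Choose a spanning tree of the graph dual to the triangulation of $S$, and let $\mathcal E$ be the set of interior edges of $S$ that it crosses. Along each $e\in\mathcal E$ attach a fin whose new vertex has type $(i,-\eps_i)$, where $i$ is the colour missing from $e$. Let $K$ be the result, and let $E$ be its one-skeleton without the edges in $\mathcal E$.

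The relative chain complex of $(K_\eps,E_\eps)$ is spanned by the triangles of $S$ and the edges in $\mathcal E$. Since $S$ is oriented, its differential is the coboundary map of the dual tree. This map is onto, with kernel generated by $[S]$. For $\delta\neq\eps$, an edge of $\mathcal E$ lies in $K_\delta$ exactly when its fin does, so the relative homology vanishes. Thus $(K,E)$ is admissible.

\medskip
\textbf{Stage (2): clearing $J^\circ$.} For every $\delta$ and every $v\in J^\circ$ lying in $T_\delta$, consider the first edge of the path from $v$ to $t^{\delta_1}$ in the tree $T_\delta$. Attach along this edge a fin with new vertex $u(v,\delta)$ of type $(3,\delta_3)$. This fin lies in the octant $\delta$ and in no other.

Then, at every $v\in J^\circ$, attach a fan $v*\Lambda^v$ over the set of all vertices outside $J$ that are joined to $v$ by an edge of $E$ or of one of these fins. Let $Y$ be the union of $E$ with the new fins and fans. Let $E'$ be the one-skeleton of $Y$ without the edges that join $J^\circ$ to vertices outside $J$.

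To see that $Y_\delta$ collapses onto $E'_\delta$, treat the vertices $v\neq t^{\delta_1}$ of $T_\delta$ in order of decreasing distance from $t^{\delta_1}$ in $T_\delta$. When we reach $v$, the only remaining triangles containing $v$ are those of $v*\Lambda^v_\delta$ and the fin with vertex $u=u(v,\delta)$. Since $\Lambda^v_\delta$ is a tree containing $u$, we can work inwards from its leaves and collapse $v*\Lambda^v_\delta$ onto the union of $\Lambda^v_\delta$ and the edge $vu$. We then collapse the fin through $vu$. This removes all triangles at $v$ and exactly the edges from $v$ to vertices outside $J$.

By $(*)$ we obtain an admissible pair whose graph has the form $J\cup D$, with $J\cap D=\{t^+,t^-\}$.

\medskip
\textbf{Stage (3): moving $D$ away.} Let $v\neq t^\pm$ be a vertex of $D$. To \emph{replace} $v$, attach a fan $v*\Lambda$ over the set of all neighbours of $v$ in $D$, delete $v$ and its edges from $D$, and add $\Lambda$ to $D$. The vertex $v$ stays in the ambient complex. In an octant containing $v$, the cone $v*\Lambda_\delta$ collapses onto the tree $\Lambda_\delta$. In the other octants there is nothing to collapse. So replacement preserves admissibility, by $(*)$.

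Give level $0$ to all vertices present after Stage~(2). For $j=1,\dots,k$ in turn, replace one after another all vertices of $D\setminus\{t^\pm\}$ of level $j-1$, and give level $j$ to the new vertices. Finally replace all vertices of $D$ of colour $3$, and give level $k+1$ to the new vertices, which have colours $1$ and $2$. Let $(P,J\cup D)$ be the resulting admissible pair. It satisfies (iii).

The vertices of $J$ have level $0$, and those of $D\setminus\{t^\pm\}$ have level at least $k$. Along an edge not containing $t^\pm$, the level changes by at most one. Hence no short path avoiding $t^\pm$ joins $J^\circ$ to $D$. Together with the $k$-convexity of $J$, this proves (ii).

It also shows that no edge joins $J^\circ$ to $D\setminus\{t^\pm\}$. Any edge with an end in $D\setminus\{t^\pm\}$ was created in Stage~(3). Either it was put into $D$ and stayed there as long as both its ends did, or it contains a replaced vertex, which is no longer in $D$. As $J$ is full and $J\cup D$ has only two colours, (i) follows.
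\end{proof}

We write $P^\eps$, $J^\eps$, $D^\eps$ for the objects of Step~\ref{piece}. To let many copies of $P^\eps$ share the edges of $D^\eps$, we use a theorem of Otto on groups without short coset cycles \cite{Ot1}, see also \cite{Ot2}.

\begin{fact}\label{otto}
For every finite set $\mathcal I$ there is a finite group $F$, generated by distinct involutions indexed by $\mathcal I$, with the following property. Write $F_\alpha$ for the subgroup generated by $\alpha\subseteq\mathcal I$. Let $2\leq n\leq k$, and let $g_i\in F$ and $\alpha_i\subseteq\mathcal I$, for $i\in\Z/n$, satisfy $g_{i+1}\in g_iF_{\alpha_i}$. Then for some $i$
$$g_iF_{\alpha_{i-1}\cap\alpha_i}\cap g_{i+1}F_{\alpha_i\cap\alpha_{i+1}}\neq\emptyset .$$
\end{fact}

Let $Q^\eps$ be the graph obtained from the one-skeleton of $P^\eps$ by deleting the vertices in $J^\circ$. Let $Q$ be the disjoint union of the eight graphs $Q^\eps$, and let $\mathcal D\subseteq Q$ be the union of the $D^\eps$. Let $M$ be the number of edges of $\mathcal D$. Apply Fact~\ref{otto} to a set $\mathcal I$ consisting of $M$ indices for each edge of $\mathcal D$. For a vertex $v$ of $Q$, let $\alpha(v)$ be the set of indices of the edges of $\mathcal D$ at $v$. It is empty if $v\notin\mathcal D$.

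We form a version of the basic construction of \cite{D}. Let $A$ be the simplicial graph with vertices $(gF_{\alpha(v)},v)$, in which $(gF_{\alpha(v)},v)$ and $(gF_{\alpha(w)},w)$ are joined for every $g\in F$ and every edge $vw$ of $Q$. Types are inherited from $Q$. Each $g\in F$ determines an embedded copy $Q_g$ of $Q$, containing a copy $\mathcal D_g$ of $\mathcal D$. Let $\Delta$ be the union of all $\mathcal D_g$.

\begin{step}\label{share}
The graph $\Delta$ has at most $|F|$ edges, and every short induced cycle of $A$ lies in a single $Q_g$.
\end{step}

\begin{proof}
The copy in $\mathcal D_g$ of an edge of $\mathcal D$ depends only on the coset of $g$ modulo the subgroup generated by the $M$ involutions of that edge. So each of the $M$ edges has at most $|F|/M$ copies.

Write a short induced cycle $\gamma$ as a concatenation of paths $\gamma_i\subseteq Q_{g_i}$, $i\in\Z/n$, with $n$ minimal, and suppose that $n\geq2$. Let $\gamma_i$ run from $y_{i-1}$ to $y_i$, and let $\alpha_i=\alpha(v_i)$, where $v_i$ is the vertex of $Q$ underlying $y_i$. Then $g_{i+1}\in g_iF_{\alpha_i}$.

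We claim that $\gamma_i\subseteq Q_g$ for every $g\in g_iF_{\alpha_{i-1}\cap\alpha_i}$. This is clear if $\alpha_{i-1}\cap\alpha_i$ is empty. Otherwise the distinct vertices $v_{i-1}$ and $v_i$ are joined by an edge of $\mathcal D$. So $y_{i-1}y_i$ is an edge of both $Q_{g_i}$ and $Q_g$. Since $\gamma$ is induced, this edge belongs to $\gamma$. If it were not $\gamma_i$ itself, it would close $\gamma_i$ up to all of $\gamma$, and $\gamma$ would lie in $Q_{g_i}$. This proves the claim.

By the claim and Fact~\ref{otto}, two consecutive paths $\gamma_i$ and $\gamma_{i+1}$ lie in a common $Q_g$. This contradicts the minimality of $n$.
\end{proof}

We can now define $L$. Fix an injection $e\mapsto g(e)$ from the edges of $\Delta$ to $F$. Take two disjoint copies $\Delta^1,\Delta^2$ of $\Delta$, let $V$ be the set of their vertices, and put
$$B=T(V)\cup\Delta^1\cup\Delta^2.$$
For each $i\in\{1,2\}$, each edge $e$ of $\Delta^i$, and each of the two $\eps$ with $e\in B_\eps$, embed $J^\eps\cup D^\eps$ in $B$ as follows.
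\begin{itemize}
\item The edge $xy$ goes to $e$.
\item The graph $D^\eps$ goes to its copy in $\mathcal D_{g(e)}$ inside the other graph $\Delta^{3-i}$.
\item The copies of $\Sigma$ at $x,y,t^+,t^-$ go to the copies of $\Sigma$ at the images of these four vertices.
\end{itemize}
Attach a new copy of $P^\eps$ along this embedding, and call it a \emph{piece}. Let $L$ be the union of $B$ and all the pieces. By Step~\ref{piece}(i), it is a signed simplicial complex.

\begin{step}\label{nerve}
The complex $L$ is $k$-large, all its octants are acyclic, and $H_2(L)\neq0$.
\end{step}

\begin{proof}
As pieces are $k$-large, for the first assertion it suffices to show that every short induced cycle $\gamma$ lies in a piece. Suppose that it does not. Then $\gamma$ is a concatenation of edges of $B$ and of \emph{excursions}, that is, segments in one piece with ends in $B$ and nonempty interior outside $B$. The ends of an excursion are neither equal nor adjacent in its piece, since otherwise $\gamma$ would lie in that piece. So an excursion is a short induced path of its piece. By Step~\ref{piece}(ii), its ends lie in the copy of $D^\eps$, and hence in $V$.

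It follows that a maximal segment of $\gamma$ consisting of edges of $T(V)$ is either all of $\gamma$ or joins two vertices of $V$. Neither is possible, as $\gamma$ is short. So $\gamma$ lies in the union of $\Delta^1$, $\Delta^2$ and the copies of the graphs $Q^\eps$ in the pieces. On each $\Delta^i$, a given pair $(g,\eps)$ is used by at most one piece. Hence this union is an induced subgraph of two disjoint copies of $A$. By Step~\ref{share}, $\gamma$ lies in the copy of some $Q^\eps$ in some $Q_g$. If $\gamma$ has a vertex outside $B$, this copy belongs to a piece, contrary to our assumption. Otherwise $\gamma$ lies in a copy of $D^\eps$. But $D^\eps$ is a full bipartite subgraph of a $k$-large complex, so it has no short induced cycle. Thus $L$ is $k$-large.

Fix $\delta$. The graph $B_\delta$ has the spanning tree $T(V)_\delta$. By excision, $H_*(L_\delta,B_\delta)$ is the direct sum of the groups in Step~\ref{piece}(iii) over all pieces. Only pieces with $\eps=\delta$ contribute, and there is exactly one such piece for each edge $e$ of $B_\delta$ outside the spanning tree. The boundary of its surface $S$ is the fundamental cycle of $e$. So the relative homology is concentrated in degree two, and $H_2(L_\delta,B_\delta)\to H_1(B_\delta)$ takes a basis to a basis. Therefore $L_\delta$ is acyclic.

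Finally, the surfaces in the two pieces attached for one edge $e$ have the same boundary. Their difference is a nonzero two-cycle, and $L$ has dimension two.
\end{proof}

Let $W$ be the right-angled Coxeter group with one generator for each vertex of $L$, adjacent generators commuting. Let $\Omega$ be its Davis complex \cite{D}. This is a three-dimensional CAT(0) cube complex with vertex set $W$, in which every vertex has link $L$. Let $G$ be the kernel of the homomorphism $W\to(\Z/2)^3$ that sends a generator of colour $i$ to the $i$-th basis vector. This homomorphism is injective on stabilizers of cubes. So $G$ acts freely and cocompactly on $\Omega$, and it is torsion-free.

\begin{step}\label{systolic}
The group $G$ is hyperbolic and $k$-systolic, and it acts properly and cocompactly on a three-dimensional systolic complex.
\end{step}

\begin{proof}
Since $L$ has no induced four-cycle, $W$ is hyperbolic by Moussong's theorem \cite[Corollary~12.6.3]{D}. The \emph{thickening} of $\Omega$ is the simplicial complex whose simplices are the sets of vertices lying in a common cube. By \cite{O1}, the thickening of a simply connected cube complex with $k$-large vertex links is simply connected and has $k$-large vertex links. So it is $k$-systolic by Fact~\ref{local}, and $G$ acts on it properly and cocompactly.

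For the last assertion, call a vertex of $\Omega$ even or odd according to its word length. The group $G$ preserves this parity. Cut each square along the diagonal joining its even vertices. Cut each three-cube into the tetrahedron spanned by its even vertices and the four remaining corners. In this $G$-invariant triangulation, an odd vertex has link $L$. An even vertex has link $L'$, the subdivision of $L$ that halves each edge and cuts each triangle into four. By Fact~\ref{local}, it remains to check that $L'$ is $6$-large.

In $L'$, the link of a vertex of $L$ is unchanged. The link of the midpoint of an edge $ab$ consists of $a$, $b$ and internally disjoint paths of length three between them. These graphs have no cycle of length less than six. Sending each midpoint to one end of its edge defines a simplicial map $L'\to L$ homotopic to the identity. So $L'$ has no homotopically nontrivial cycle of length less than six, and Fact~\ref{local} applies.
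\end{proof}

\begin{step}
There is an epimorphism $G\to\Z$ whose kernel $H$ is of type $\FP$ and is not finitely presented.
\end{step}

\begin{proof}
We use the Morse function of \cite{JNW} associated with the colouring. Let a generator of type $(i,\pm)$ act on $\mathbf R^3$ as the reflection in the plane $x_i=\pm\frac12$. Adjacent generators have different colours, so this defines an action of $W$, in which $G$ acts by translations. The orbit map $w\mapsto w\cdot0$ extends to an equivariant map $\Omega\to\mathbf R^3$ that is an isometry on each cube. Let $h:\Omega\to\mathbf R$ be the sum of its coordinates. Then $h$ is affine on cubes and nonconstant on edges, and $h(gz)=h(z)+\varphi(g)$ for a homomorphism $\varphi$ from $G$ onto $2\Z\cong\Z$. Put $H=\ker\varphi$.

Let $w\cdot0=(n_1,n_2,n_3)$, and let $s$ be a generator of type $(i,\pm)$. Then $h(ws)-h(w)=\pm(-1)^{n_i}$. So the ascending and descending links of $w$ are two opposite octants of $L$, and they are acyclic by Step~\ref{nerve}. By the Morse lemma of Bestvina and Brady \cite[Corollary~2.6 and Theorem~4.1]{BB}, the level set $h^{-1}(0)$ is acyclic. As $H$ acts on it freely and cocompactly, $H$ is of type $\FP$.

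Osajda \cite[Theorem~1 and Corollary~1]{O2} proved that a finitely presented normal subgroup of a systolic group has finite index or is virtually free. Suppose that $H$ is finitely presented. By Step~\ref{systolic} it is then virtually free, and being torsion-free it is free. So $G=H\rtimes\Z$ has cohomological dimension at most two. On the other hand, $H_2(L)\neq0$ and $\dim L=2$ give $H^2(L)\neq0$. So $G$ has cohomological dimension three by \cite[Corollary~8.5.5]{D}, a contradiction.
\end{proof}

Systolic groups are finitely presented, so $H$ is not systolic. This completes the proof of Theorem~\ref{neg}.

\begin{remark}
The level set $h^{-1}(0)$ is two-dimensional and $H$ is not free, so $H$ has cohomological dimension two. Thus in Theorem~\ref{pos}(b) and in Gersten's theorem, the restriction on the dimension cannot be moved from the ambient space or group to the subgroup. The example also shows that Osajda's theorem on normal subgroups does not extend to subgroups of type $\FP$.

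For $k\geq7$, the $k$-systolic complex in Step~\ref{systolic} has dimension seven, and the three-dimensional one is only shown to be $6$-systolic. We do not know whether a single complex can be both three-dimensional and $k$-systolic in Theorem~\ref{neg}.
\end{remark}

\end{document}
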